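\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\bC{\mathbb C}\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\bP{\mathbb P}\def\bV{\mathbb V}\def\bW{\mathbb W}
\def\bi{\mathbf i}\def\bh{\mathbf h}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fe{\mathfrak e}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fn{\mathfrak n}\def\fs{\mathfrak s}
\def\fz{\mathfrak z}\def\fsl{\mathfrak{sl}}
\def\tEnd{\mathrm{End}}\def\tGr{\mathrm{Gr}}\def\tSym{\mathrm{Sym}}
\def\tad{\mathrm{ad}}\def\tim{\mathrm{im}}\def\e{\varepsilon}

\begin{document}
\title[Non-algebraic degenerations]{Degenerations of Hodge structure that do not come from algebraic geometry}
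\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the following question: \emph{Is every degeneration permitted by Hodge theory realized by algebraic varieties?} Consider a projective morphism
\begin{equation}\label{E:f}
 f:\mathcal X\longrightarrow\Delta^r,\qquad \mathcal X\subset\bP^M\times\Delta^r,
\end{equation}
that is smooth over $(\Delta^*)^r$. After a finite base change the monodromy on the cohomology of a fibre is unipotent. By Schmid's theorem \cite{Sc}, its logarithms $N_1,\dots,N_r$ belong to a nilpotent orbit. Nilpotent orbits can be described by linear algebra \cite{CKS}, and they have been classified in order to list the ways in which a variety can degenerate. Green, Griffiths and Robles \cite{GGR} described the extremal cases. Kerr, Pearlstein and Robles \cite{KPR} determined the possible Hodge diamonds and organized the several-variable degenerations by the diamonds attached to the faces of the monodromy cone; see also \cite{BPR,Ro}.

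In one variable nothing on this list is superfluous. Every diamond is attained by symmetric powers of $H^1$ of a degenerating elliptic curve, tensored with constant Hodge structures. In weight one and for K3 type, every rational nilpotent cone appears on a Shimura variety. We show that in general \emph{the answer is no, and that the failure can already be seen in the sizes of the Jordan blocks of the monodromy}.

By a \emph{local variation} we mean a polarized variation of $\bQ$--Hodge structure over $(\Delta^*)^r$ whose monodromy is unipotent and preserves a lattice. We shrink $\Delta$ freely. A rational nilpotent orbit defines a local variation once the $N_i$ are multiplied by a suitable integer.

\begin{definition}\label{d:alg}
A local variation $\bW$ is \emph{algebraic} if there are a polarized variation of $\bZ$--Hodge structure $\bV$ on a smooth quasi-projective variety $S$, a smooth projective compactification $\overline S$, and a meromorphic map $g:\Delta^r\dashrightarrow\overline S$, with the following property. Off a proper analytic subset of $\Delta^r$, the map $g$ is holomorphic with values in $S$, and $\bW\simeq g^*\bV_\bQ$.
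\end{definition}

The cohomology of the family \eqref{E:f} is algebraic in every degree, and so is its primitive cohomology. Indeed, the classifying map to the Hilbert scheme is meromorphic on $\Delta^r$ by flattening \cite{Hi}. For $S$ one takes a smooth open subset of the Zariski closure of its image.

\subsection{Numerical obstructions}

For $I\subset\{1,\dots,r\}$ set $N_I=\sum_{i\in I}N_i$. The \emph{Jordan type} of a local variation, or of a nilpotent orbit, is the function
\[
 I\ \longmapsto\ \{\text{sizes of the Jordan blocks of $N_I$ that have size at least two}\},
\]
with multiplicities. It is determined by the Hodge diamonds of the faces. It does not record the weight or the rank, and it is unchanged when a summand with trivial monodromy is added.

\begin{theorem}\label{T:num}
Let $\bh=(h^{p,q})$ be Hodge numbers of weight $n$ that satisfy one of the following:
\begin{enumerate}
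\item[(a)] $n=2$, $\ h^{2,0}\ge3$ and $h^{1,1}>2h^{2,0}$;
\item[(b)] $n=2m+1\ge3$, $\ h^{m+1,m}\ge10$ and $h^{m+2,m-1}\ge3$;
\item[(c)] $n=2m\ge4$, $\ h^{m,m}\ge13$, $\ h^{m+1,m-1}\ge10$ and $h^{m+2,m-2}\ge3$.
\end{enumerate}
Then there is a rational nilpotent orbit with Hodge numbers $\bh$ whose Jordan type is not that of any algebraic local variation with Hodge numbers $\bh$.

In cases \emph{(b)} and \emph{(c)} the orbit has nine variables, and its Jordan type is not that of any algebraic local variation at all. In particular it does not occur on the cohomology of any family \eqref{E:f}, in any dimension or degree.
\end{theorem}

\noindent The theorem is proved in Section \ref{S:num}. In the language of \cite{KPR}, it says that these period domains have polarizable cubes that no algebraic degeneration realizes.

\subsection{Obstructions in few variables}

If we prescribe the monodromy itself, then three variables are enough. The examples are built from number fields.

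\begin{theorem}\label{T:field}
Suppose that $n\ge2$, $d\ge3$, $1\le a<d$ and $a+n\ge5$. There is a rational Hodge--Tate nilpotent orbit $(M;N_1,\dots,N_d)$ of weight $n$, with Hodge numbers $(a,d,\dots,d,a)$, such that:
\begin{enumerate}
\item[(a)] No algebraic local variation has monodromy logarithms $N_1,\dots,N_d$.
\item[(b)] For $k\ge1$, no algebraic local variation has monodromy logarithms $N_0',\dots,N_d'$ such that $(N_0')^{k+1}=0$ and $N_1',\dots,N_d'$ act on the image of $(N_0')^k$ as $N_1,\dots,N_d$ act on $M$.
\end{enumerate}
The same holds if the $N_i$ are replaced by positive rational multiples.
\end{theorem}

\noindent The theorem is proved in Section \ref{S:field}. The smallest example has three variables and Hodge numbers $(2,3,3,2)$. Tensor it with a degenerating elliptic curve in a fourth variable. Then part (b), with $k=1$, gives

\begin{corollary}
There are commuting unipotent matrices $T_0,\dots,T_3\in\mathrm{GL}_{20}(\bZ)$ that form the monodromy of a polarized variation of Hodge structure over $(\Delta^*)^4$, and such that no family \eqref{E:f} has monodromy $T_i\oplus\mathrm{Id}$ on a cohomology group, whatever the size of the identity block.
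\end{corollary}

In weight two, Theorem \ref{T:field} settles the Hodge--Tate case whenever $h^{2,0}\ne2$. Non-algebraic rational Hodge--Tate cones then exist if and only if $h^{1,1}>h^{2,0}\ge3$ (Remark \ref{R:sharp}).

\subsection{Walls}

Both theorems follow from a constraint that holds at every boundary point of every algebraic family. Let $\bV$ be a polarized variation of $\bZ$--Hodge structure on a smooth connected quasi-projective variety $S$, with fibre $(V,Q)$. Let $x_o$ be a point of a normal crossing compactification at which the local monodromy is unipotent. Write
\begin{itemize}
\item $\fg$ for the Lie algebra of the Zariski closure of the global monodromy group;
\item $\fa\subset\fg$ for the $\bQ$--span of the monodromy logarithms at $x_o$;
\item $V_\bC=\bigoplus I^{p,q}$ for the Deligne splitting of the limiting mixed Hodge structure, and $V^p=\bigoplus_qI^{p,q}$;
\item $\fe^k$ for the space of elements of $\tEnd(V_\bC,Q)$ that map each $V^p$ to $V^{p+k}$.
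\end{itemize}
For $\fb\subset\fa$, let $\fz(\fb)$ be the centralizer of $\fb$ in $\fe^{-1}$. It always contains $\fa_\bC$.

\begin{definition}
A \emph{wall} is a $\bQ$--hyperplane $\fb\subset\fa$ with $\fz(\fb)\ne\fa_\bC$. We denote by $\fa_0$ the set of elements of $\fa$ that lie in every wall.
\end{definition}

\begin{theorem}\label{T:wall}
The subspace $\fa_0$ is contained in an ideal $\fh\subset\fg$ that underlies a subvariation of $\tEnd\,\bV$ with Hodge types among $(-1,1)$, $(0,0)$ and $(1,-1)$.
\end{theorem}

\noindent The theorem is proved in Section \ref{S:wall}. An ideal with these Hodge types is a factor of Shimura type. So if $\fg$ has no such factor, then \emph{the equations of the walls span $\fa^*$}. This is a condition on the nilpotent orbit alone, and the orbit theorems do not imply it.

The reason is that the period map can differ from its nilpotent orbit only by exponentially small terms, and the leading such terms are attached to walls. A direction that lies in every wall is never corrected. Global monodromy then spreads this direction out into a Hermitian symmetric factor.

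The closest earlier result is the theorem of Friedman and Laza \cite{FL} that a semi-algebraic horizontal subvariety with strongly quasi-projective quotient is Hermitian symmetric. Cecotti \cite{Ce} used the same principle to show that a non-symmetric cubic prepotential must receive instanton corrections. The global step of our proof follows their idea. Those results assume that the corrections are absent. Here their absence, in a given direction, is deduced from the monodromy. The local step uses the normal form of \cite{CK2,CF} and a version of Deligne's canonical coordinates \cite{De}. It is a boundary analogue of the rigidity of maximal integral elements \cite{Ma}. Finally, Khelifa \cite{Kh} has shown that global period images of level at least three are much smaller than local ones can be. His bound limits the dimension of a monodromy cone in terms of the Hodge numbers and the Mumford--Tate group. Our obstructions include weight two and need as few as three variables. Those of Theorems \ref{T:num}(b,c) and \ref{T:field} do not depend on the Hodge numbers of the family.

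Three questions are left open. We have no example in two variables. We have none with Hodge numbers $(1,d,d,1)$ or $(2,d,2)$, where the horizontal distribution is a contact distribution. And we do not decide whether every rational nilpotent cone is a direct summand of an algebraic one when the complement is allowed arbitrary monodromy.

\subsection{Notation}

\begin{itemize}
\item $t_j=e^{2\pi\bi z_j}$ are coordinates on a polydisc.
\item $W(N)$ is the weight filtration of a nilpotent $N$, centred at zero.
\item $\mathsf S^k$ is the irreducible $\fsl_2$--module of dimension $k+1$. We also use it for the corresponding one-variable Hodge--Tate nilpotent orbit of weight $k$.
\item $c^2$ is the symmetric bilinear form $c\otimes c$ attached to a linear form $c$.
\end{itemize}

\section{Algebraic degenerations}

\subsection{Results from Hodge theory}\label{S:facts}

We use the following standard facts. In the first three, $N_1,\dots,N_r$ are the monodromy logarithms of a local variation of weight $n$.

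\begin{enumerate}
\item[(H1)] The filtration $W(\sum_{i\in I}y_iN_i)$ does not depend on the $y_i>0$, and each $N_i$ with $i\in I$ lowers it by two. For disjoint $I$ and $J$, the filtration $W(N_{I\cup J})$ induces on $\tGr_j^{W(N_J)}$ the weight filtration of $N_I$, shifted by $j$ \cite{CK1}.
\item[(H2)] The $N_i$ have type $(-1,-1)$ for the limiting mixed Hodge structure, and $Q$ pairs $I^{p,q}$ with $I^{n-p,n-q}$. The weight filtration is split by a real grading, compatible with $Q$, for which every $N_i$ has degree $-2$ \cite{Sc,CKS}.
\item[(H3)] Each $\tGr_k^{W(N_J)}$ underlies a polarizable variation of Hodge structure on the open boundary stratum indexed by $J$. Its local monodromy logarithms are induced by the $N_i$ with $i\notin J$. The same holds along the strata of a normal crossing compactification with unipotent local monodromy \cite{Sc}, \cite[\S2]{CK2}.
\item[(H4)] A mixed Hodge structure that is polarized by every element of an open cone spanned by commuting $N_i$ defines a nilpotent orbit \cite[(4.66)]{CKS}.
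\item[(H5)] For a polarized variation of $\bZ$--Hodge structure on a quasi-projective variety, the connected algebraic monodromy group is normal in the derived generic Mumford--Tate group \cite{An}. Hence $\fg$ is semisimple, and every monodromy-invariant rational ideal of $\fg$ underlies a subvariation of $\tEnd\,\bV$.
\end{enumerate}

\subsection{Graded modules}\label{S:mod}

Our examples are Lefschetz modules in the sense of \cite{LL}. A \emph{graded module} $(M,\fa)$ consists of:
\begin{itemize}
\item a vector space $M=M_0\oplus\dots\oplus M_n$ over $\bQ$, $\bR$ or $\bC$, with $M_0\neq0$;
\item a nondegenerate symmetric form $\langle\,,\rangle$ that pairs $M_k$ with $M_{n-k}$;
\item a $\bQ$--space $\fa$ of commuting self-adjoint operators of degree one, such that $\fa\otimes\bC$ acts faithfully.
\end{itemize}
Set $Q(u,v)=(-1)^k\langle u,v\rangle$ for $u\in M_k$. An operator of degree one is self-adjoint exactly when it lies in $\tEnd(M,Q)$. We define $\fz(\fb)$ to be the space of complex self-adjoint operators of degree one that commute with $\fb$, and define walls as before.

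An element $N\in\fa_\bC$ is \emph{Lefschetz} if $N^{n-2k}:M_k\to M_{n-k}$ is bijective for $2k\le n$. There is then a unique operator $\Lambda$ of degree $-1$ such that $[\Lambda,N]$ acts on $M_k$ by $n-2k$. If $u\in M_k$ is \emph{primitive}, meaning that $N^{n-2k+1}u=0$, then
\begin{equation}\label{E:Lambda}
 \Lambda N^ju=j\,(n-2k-j+1)\,N^{j-1}u .
\end{equation}
A real Lefschetz element is \emph{positive} if $(-1)^k\langle u,N^{n-2k}u\rangle>0$ for all nonzero real primitive $u\in M_k$. This is an open condition. Suppose that $M$ is rational and that every element of the open cone spanned by $N_1,\dots,N_r\in\fa$ is positive. Then (H4), applied to $I^{p,p}=M_{n-p}\otimes\bC$, gives a rational Hodge--Tate nilpotent orbit of weight $n$.

\subsection{Reduction to a boundary point}

Let $M$ be a vector space and $\fa$ a $\bQ$--space of operators on it. We say that $(M,\fa)$ \emph{occurs at infinity} if there are $(S,\bV,x_o)$ as in Theorem \ref{T:wall} and a linear isomorphism $M_\bC\simeq V_\bC$ that carries $\fa$ into the $\bQ$--span of the monodromy logarithms at $x_o$. The isomorphism is not required to respect any grading or bilinear form.

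\begin{lemma}\label{L:red}
Let $\bW$ be an algebraic local variation, with fibre $V$ and monodromy logarithms $N_1,\dots,N_r$.
\begin{enumerate}
\item[(a)] The space $V$, with the span of the $N_i$, occurs at infinity.
\item[(b)] If $N_1^{k+1}=0$, then $\tim\,N_1^k$, with the span of the restrictions of $N_2,\dots,N_r$, occurs at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S'\to S$ be a finite \'etale cover that trivializes $\bV/3\bV$. Choose a normal crossing compactification $\overline S{}'$ that maps to $\overline S$. Its local monodromies are quasi-unipotent \cite[(4.5)]{Sc} and trivial modulo $3$, hence unipotent. After a base change $t_i\mapsto t_i^m$, which only rescales the $N_i$, the map $g$ lifts to $S'$. The lift is meromorphic, because its graph is open in a component of the fibre product of the graph of $g$ with $\overline S{}'$. So we may assume that $\overline S\setminus S$ is a simple normal crossing divisor with unipotent local monodromies.

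Embed $\overline S$ in a projective space and write $g=[g_0:g_1:\cdots]$ with holomorphic germs $g_j$. Let $\phi\ne0$ be a germ that vanishes on the analytic subset excluded in Definition \ref{d:alg}. For an integer $\kappa>0$ substitute
\[
 t_i=\tau_i\,\tau_{i+1}^{\kappa}\,\tau_{i+2}^{\kappa^2}\cdots\tau_r^{\kappa^{r-i}} .
\]
The exponent of $\tau_j$ in $t^\alpha$ is $\sum_{i\le j}\alpha_i\kappa^{j-i}$. So if $\alpha$ precedes $\beta$ lexicographically and $\kappa\ge|\alpha|$, then $t^\alpha$ divides $t^\beta$ as monomials in $\tau$. For large $\kappa$, the germ $\phi$ and the nonzero $g_j$ therefore become monomials times units, and these monomials are totally ordered by divisibility. Thus $g$ becomes holomorphic at $\tau=0$ and maps a punctured polydisc into $S$. Let $x_o$ be the image of $\tau=0$, and let $N_j'$ be the monodromy logarithms there.

The local equations of the boundary components at $x_o$ pull back to monomials times units. Hence the monodromy logarithm around each $\tau_j=0$ is a nonnegative integral combination of the $N'_i$. That logarithm is $\sum_{i\le j}\kappa^{j-i}N_i$. This proves (a).

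It also shows that $N_1=\sum_{j\in J}b_jN_j'$ for some $J$, with all $b_j>0$. By (H1) we have $W(N_1)=W(N'_J)$, and the $N_j'$ with $j\in J$ act trivially on the graded pieces. By (H3),
\[
 \tGr_k^{W(N_1)}=V/\ker N_1^k\simeq\tim\,N_1^k
\]
underlies a polarizable integral variation on the open stratum indexed by $J$. This stratum is quasi-projective, and its closure is a normal crossing compactification containing $x_o$. The monodromy logarithms at $x_o$ are induced by the remaining $N'_j$. This proves (b).
\end{proof}

\section{Walls of a monodromy cone}\label{S:wall}

\subsection{The period map near the boundary}

We keep the notation of Theorem \ref{T:wall}. Choose coordinates $t_1,\dots,t_m$ centred at $x_o$ such that the boundary is contained in $\{t_1\cdots t_m=0\}$. Let $N_j$ be the monodromy logarithm around $t_j=0$, which is zero if this is not a boundary component. For $v\in\bQ^m$ put $N_v=\sum v_jN_j$.

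Let $F$ be the limiting Hodge filtration. The nilpotent Lie algebra $\fe^{<0}=\bigoplus_{k<0}\fe^k$ is a complement to the stabilizer of $F$. By the nilpotent orbit theorem, the lifted period map is therefore
\begin{equation}\label{E:E}
 \tilde\Phi(z)=E(z)\cdot F,\qquad E(z)=e^{\sum z_jN_j}\,e^{\Gamma(t)},
\end{equation}
where $\Gamma$ is holomorphic with values in $\fe^{<0}$ and $\Gamma(0)=0$; see \cite[\S2]{CF}. Let $\gamma$ be the $\fe^{-1}$--component of $\Gamma$, and put
\[
 X=\sum z_jN_j+\gamma(t).
\]
The form $E^{-1}dE$ takes values in $\fe^{<0}$, and its $\fe^{-1}$--component is $dX$. Horizontality says that the other components vanish. With the Maurer--Cartan equation this gives
\begin{equation}\label{E:MC}
 E^{-1}dE=dX,\qquad dX\wedge dX=0 .
\end{equation}

\subsection{Proof of Theorem \ref{T:wall}}

We may assume that $\fa_0\ne0$. Then some hyperplane is not a wall, and so $\fz(\fa)=\fa_\bC$. Fix a nonzero $N=N_{v_0}\in\fa_0$. The proof has four steps.

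\subsubsection*{Step 1: choice of coordinates}
Choose a complement $\fc$ to $\fa_\bC$ in $\fe^{-1}$. Write $\gamma=\sum f_jN_j+\gamma'$, where $\gamma'$ takes values in $\fc$ and the $f_j$ are holomorphic with $f_j(0)=0$. The functions $t_je^{2\pi\bi f_j}$ are again coordinates at $x_o$. In these coordinates, which we continue to call $t_j$,
\[
 X=\sum z_jN_j+\sum_{\lambda\ne0}\gamma_\lambda t^\lambda,\qquad\gamma_\lambda\in\fc .
\]
Here $\lambda$ runs over $\bZ_{\ge0}^m$, and we regard it as a linear form on $\bQ^m$. The derivative of $X$ along $\partial_v=\sum v_j\,\partial/\partial z_j$ is
\[
 \partial_vX=N_v+2\pi\bi\sum\lambda(v)\,\gamma_\lambda t^\lambda .
\]

\subsubsection*{Step 2: there are no corrections in the direction of $N$}
We claim that $\lambda(v_0)\gamma_\lambda=0$ for all $\lambda$. If not, take a counterexample with $|\lambda|$ minimal. By \eqref{E:MC} we have $[\partial_{v_0}X,\partial_vX]=0$ for all $v$. The coefficient of $t^\lambda$ in this equation is
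\[
 \lambda(v)[N,\gamma_\lambda]-\lambda(v_0)[N_v,\gamma_\lambda]
 +2\pi\bi\sum_{\mu+\mu'=\lambda}\mu(v_0)\,\mu'(v)\,[\gamma_\mu,\gamma_{\mu'}]=0,
\]
where $\mu$ and $\mu'$ are nonzero. The sum vanishes by minimality. Since $\lambda(v_0)\ne0$, it follows that $\gamma_\lambda$ commutes with
\[
 \fb=\{N_v:\lambda(v)=0\}.
\]
Now $\fa=\fb+\bQ N$. So either $\fb=\fa$, or $\fb$ is a rational hyperplane that does not contain $N$ and hence is not a wall. In both cases $\fz(\fb)=\fa_\bC$. Thus $\gamma_\lambda\in\fa_\bC\cap\fc=0$, a contradiction.

\subsubsection*{Step 3: $N$ is horizontal everywhere}
By Step 2, $\partial_{v_0}X=N$. So $N$ commutes with $dX$, and
\[
 d(ENE^{-1})=E\,[dX,N]\,E^{-1}=0 .
\]
To find the constant value of $ENE^{-1}$, use the original coordinates and put all $z_j=\bi y$ in \eqref{E:E}. As $y\to\infty$, $\Gamma$ decays exponentially, while $e^{\sum z_jN_j}$ grows polynomially and commutes with $N$. Hence $ENE^{-1}=N$. Since $NF^p\subset F^{p-1}$, we obtain
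\begin{equation}\label{E:hor}
 N\,\tilde\Phi^p\subset\tilde\Phi^{p-1}\qquad\text{for all }p .
\end{equation}
This holds on an open subset of the universal cover of $S$. By analytic continuation it holds on the whole universal cover.

\subsubsection*{Step 4: monodromy}
Because $\tilde\Phi$ is equivariant, \eqref{E:hor} also holds for every conjugate of $N$ by the global monodromy group. Let $\fh$ be the $\bQ$--span of all such conjugates of elements of $\fa_0$. It is a subspace of $\fg$ that is invariant under monodromy, hence under its Zariski closure. So it is an ideal, and by (H5) it underlies a subvariation of weight zero. By \eqref{E:hor} it is contained in $F^{-1}\tEnd\,\bV$. Hodge symmetry leaves only the types $(-1,1)$, $(0,0)$ and $(1,-1)$. \qed

\medskip

The ideal $\fh$ is stable under the $\tad\,N_j$. So every element of $\fh$ satisfies \eqref{E:hor} for the filtration $e^{\Gamma(t)}F$, and in the limit for $F$. We record the consequence
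\begin{equation}\label{E:h2}
 \fh_\bC\cap\fe^{-2}=0 .
\end{equation}

\subsection{A criterion}

The next result turns Theorem \ref{T:wall} into a finite computation.

\begin{proposition}\label{P:crit}
Let $(M,\fa)$ be a graded module, with a Lefschetz element $N_0\in\fa_\bC$ and associated operator $\Lambda$. Suppose that:
\begin{enumerate}
\item[(i)] every endomorphism of $M_\bC$ of degree zero that commutes with $\fa$ is a scalar;
\item[(ii)] a subspace $\fs\subset\fa$ is contained in every wall;
\item[(iii)] $[[\Lambda,x],y]\notin\fa_\bC$ for some $x\in\fa_\bC$ and $y\in\fs_\bC$.
\end{enumerate}
Then $(M,\fa)$ does not occur at infinity.
\end{proposition}

\begin{proof}
Suppose that it does, and identify $M_\bC$ with $V_\bC$. We first match the gradings. Let $H$ act on $M_k$ by $k$, and let $H'$ act on $V^p$ by $-p$. Both satisfy $[H,N]=[H',N]=N$ for $N\in\fa$. So $H'-H$ lies in the commutant $\mathcal C$ of $\fa$. The algebra $\mathcal C$ is graded by $H$. It has no elements of negative degree, because its elements commute with the Lefschetz element $N_0$. By (i), $\mathcal C=\bC\oplus\fn$, where $\fn$ is the part of positive degree. Write $H'=H+c+\xi$ with $c\in\bC$ and $\xi\in\fn$. If $\xi_j$ is the lowest term of $\xi$, of degree $j$, then conjugation by $1+\xi_j/j$ removes it and changes only higher terms. After repeating this, we may assume that the two gradings agree up to a shift.

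By (H2), the polarization of $\bV$ now pairs $M_k$ with $M_{n-k}$. It is $\fa$--invariant, so by (i) it is a multiple of the form $Q$ of Section \ref{S:mod}. Hence $\fe^{-1}$ is the space of self-adjoint operators of degree one, and the two meanings of $\fz(\fb)$ agree.

By (iii), $\fs\neq0$. So by (ii) some hyperplane is not a wall, and $\fz(\fa)=\fa_\bC$. All the monodromy logarithms at $x_o$ lie in $\fz(\fa)$. Therefore their $\bQ$--span is exactly $\fa$. Theorem \ref{T:wall} gives $\fs\subset\fh$.

Next we show that $\Lambda\in\fg_\bC$. By (H5), $\fg$ is a subvariation of $\tEnd\,\bV$. Let $\rho$ be the orthogonal projection onto it. This is a morphism of variations, so it commutes with $\tad\,\fa$ and preserves the Deligne splitting. Since $(\tad\,N_0)^2\Lambda=-2N_0$ lies in $\fg_\bC$, we have
\[
 (\tad\,N_0)^2\rho(\Lambda)=(\tad\,N_0)^2\Lambda .
\]
By the representation theory of $\fsl_2$, the map $(\tad\,N_0)^2$ is injective on operators of the degree of $\Lambda$. Hence $\rho(\Lambda)=\Lambda$.

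Since $\fh$ is an ideal, $[[\Lambda,x],y]$ lies in $\fh_\bC\cap\fe^{-1}$. Its bracket with any element of $\fa$ lies in $\fh_\bC\cap\fe^{-2}$, which is zero by \eqref{E:h2}. So it belongs to $\fz(\fa)=\fa_\bC$. This contradicts (iii).
\end{proof}

\section{Non-algebraic Jordan types}\label{S:num}

\subsection{A module of weight two}

In a graded module with $n=2$, a self-adjoint operator of degree one is determined by its restriction $M_0\to M_1$, and this restriction is arbitrary. For two such operators define a bilinear form on $M_0$ by
\[
 q(N,N')(u,u')=\langle Nu,N'u'\rangle .
\]
The operators commute if and only if $q(N,N')$ is symmetric. Also
\[
 \mathrm{rank}\,N=2\,\mathrm{rank}\,N|_{M_0},\qquad\mathrm{rank}\,N^2=\mathrm{rank}\,q(N,N).
\]

Fix $a\ge3$ and $\nu\ge1$. Let $U$ be a vector space of dimension $a$, and let $c_1,\dots,c_\nu\in U^*$ be nonzero. Put
\[
 M_0=U,\qquad M_1=U\oplus U^*\oplus E,\qquad M_2=U^*,
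\]
where $E$ has basis $e_1,\dots,e_\nu$. Pair $M_0$ with $M_2$ in the natural way. On $M_1$ use the form
\[
 \big\langle(u,\phi,\textstyle\sum v_je_j),(u',\phi',\sum v_j'e_j)\big\rangle=\phi(u')+\phi'(u)-\sum v_jv_j' .
\]
For scalars $h,\ell_1,\dots,\ell_\nu$ and a symmetric form $B\in\tSym^2U^*$, viewed as a map $U\to U^*$, define
\begin{equation}\label{E:model}
 N(h,B,\ell)\,u=\Big(hu,\ Bu,\ \sum\ell_jc_j(u)e_j\Big).
\end{equation}
These operators commute, since
\begin{equation}\label{E:q}
 q\big(N(h,B,\ell),N(h',B',\ell')\big)=hB'+h'B-\sum\ell_j\ell_j'c_j^2 .
\end{equation}

\begin{proposition}\label{P:model}
Take the data above over $\bC$. Let $\fa$ be any $\bQ$--form of the space of operators \eqref{E:model} for which $\{N(0,B,0)\}$ is the complexification of a subspace $\fs\subset\fa$. Then $(M,\fa)$ does not occur at infinity.
\end{proposition}

\begin{proof}
Identify $U$ with $U^*$ by a nondegenerate symmetric form. Then $N_0=N(1,\mathrm{Id},0)$ is Lefschetz. We check the hypotheses of Proposition \ref{P:crit}.

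(i) An endomorphism of degree zero that commutes with $\fa$ preserves $\ker B\subset U$ for every symmetric $B$. Every line is such a kernel, so the endomorphism is scalar on $M_0$. Since $M_0$ generates $M$, it is scalar on $M$.

(ii) Let $\Gamma u=(Pu,Cu,\sum\lambda_j(u)e_j)$ be a self-adjoint operator of degree one. Let $\omega:\fa_\bC\to\bigwedge^2U^*$ send $N$ to the skew part of $q(\Gamma,N)$. For $N=N(h,B,\ell)$ this is the skew part of
\[
 B(Pu,u')+h\,(Cu)(u')-\sum\ell_j\lambda_j(u)c_j(u').
\]
The kernel of $\omega$ is the set of elements of $\fa_\bC$ that commute with $\Gamma$.

Suppose that $P$ is not a scalar, and choose $u$ with $Pu\notin\bC u$. If $Bu=0$, then contracting $\omega(N(0,B,0))$ with $u$ gives $B(Pu,\cdot)$, up to a constant factor. In this way we obtain every linear form that vanishes on $u$. Thus
\begin{equation}\label{E:rank}
 P\text{ not scalar}\quad\Longrightarrow\quad\mathrm{rank}\,\omega|_{\fs_\bC}\ge a-1\ge2 .
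\end{equation}
Now let $\fb$ be a wall, and take $\Gamma\in\fz(\fb)$ outside $\fa_\bC$. Then $\omega$ has rank at most one. So $P$ is a scalar, and $\omega$ vanishes on $\fs$. If $\omega$ were zero, then $C$ would be symmetric and each $\lambda_j$ would be a multiple of $c_j$, so that $\Gamma\in\fa_\bC$. Hence $\omega\neq0$, and $\fb_\bC=\ker\omega$ contains $\fs$.

(iii) By \eqref{E:Lambda}, on $M_1$ we have $\Lambda(u,\phi,v)=u+\phi$. Take $x=N(0,0,(1,0,\dots,0))$ and $y=N(0,B,0)$. Then $xy=0$ by \eqref{E:q}. For $u\in M_0$ we have $\Lambda u=0$ and $\Lambda xu=0$. Therefore
\[
 [[\Lambda,x],y]\,u=-x\Lambda yu=\big(0,\,0,\,-c_1(Bu)e_1\big).
\]
This is not of the form \eqref{E:model} if $B$ is chosen so that $c_1\circ B\notin\bC c_1$.
\end{proof}

\subsection{The cone}\label{S:cone}

Now take the data over $\bQ$, with the $c_j$ pairwise non-proportional. Let $\delta_{01},\dots,\delta_{0a}$ be a basis of $U^*$. Put $\delta_{ij}=\delta_{0i}-\delta_{0j}$ for $1\le i<j\le a$. The forms $\delta_\e$ are thus indexed by the edges $\e$ of the complete graph on $\{0,\dots,a\}$. Define
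\[
 A_\e=N(0,\delta_\e^2,0),\qquad A_*=N(1,0,0),\qquad A_j=N(1,\tfrac12c_j^2,\ell^{(j)}),
\]
where $1\le j\le\nu$ and $\ell^{(j)}$ is the $j$th unit vector. By \eqref{E:q},
\begin{gather*}
 q(A_\e,A_{\e'})=q(A_*,A_*)=q(A_j,A_j)=0,\qquad q(A_*,A_\e)=q(A_j,A_\e)=\delta_\e^2,\\
 q(A_*,A_j)=\tfrac12c_j^2,\qquad q(A_j,A_{j'})=\tfrac12(c_j^2+c_{j'}^2)\quad(j\ne j').
\end{gather*}
So $q(N,N)$ is positive definite for every $N$ in the open cone spanned by these operators. The form on $M_1$ has signature $(a,a+\nu)$. It is therefore negative definite on $(NM_0)^\perp$, which is the primitive part of $M_1$. Thus $N$ is positive.

We obtain a rational nilpotent orbit with Hodge numbers $(a,2a+\nu,a)$, in $\binom{a+1}2+1+\nu$ variables. Call its Jordan type $\mathcal J(a,\nu)$. It has the following properties.
\begin{enumerate}
\item[(J1)] The sum of all the generators has $a$ blocks of size three, and no other nontrivial blocks.
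\item[(J2)] The operators $A_*$, $A_j$ and $\sum_\e A_\e$ have square zero, and $A_j$ has rank $2a$.
\item[(J3)] For a set $I$ of edges, the rank of $(A_*+\sum_{\e\in I}A_\e)^2$ is the dimension of the span of the $\delta_\e$ with $\e\in I$.
\item[(J4)] The rank of $(A_*+A_j)^2$ is one. For $j\ne j'$, the rank of $(A_j+A_{j'})^2$ is two.
\end{enumerate}
The point of this choice of generators is that these ranks determine the shape of the module.

\begin{lemma}\label{L:recog}
Consider a local variation of Jordan type $\mathcal J(a,\nu)$ and rank $4a+\nu$. Assume that $\nu=1$, or that the Hodge numbers are $(a,2a+\nu,a)$. Then its complexified fibre, with the $\bQ$--span of the monodromy logarithms, is isomorphic to a module as in Proposition \ref{P:model}. In particular it does not occur at infinity.
\end{lemma}

\begin{proof}
Denote the monodromy logarithms again by $A_\e$, $A_*$ and $A_j$. The polarization is symmetric, because either the rank is odd or the weight is two. By (H2) and (J1), the real fibre is a graded module $M_0\oplus M_1\oplus M_2$, with dimensions $a$, $2a+\nu$ and $a$. Put $U=M_0$. By (H1), properties (J2)--(J4) continue to hold if the summands are given arbitrary positive coefficients. In particular
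\[
 q(A_\e,A_{\e'})=q(A_*,A_*)=q(A_j,A_j)=0 .
\]

Put $B_\e=q(A_*,A_\e)$. By (J3), $B_\e=\pm\beta_\e^2$ for a nonzero linear form $\beta_\e$. Applying (J3) to the edges at the vertex $0$, to pairs of edges and to triangles, we find:
\begin{itemize}
\item the $\beta_{0i}$ form a basis of $U^*$;
\item no two of the $\beta_\e$ are proportional;
\item $\beta_{0i}$, $\beta_{0j}$ and $\beta_{ij}$ are linearly dependent.
\end{itemize}
So $\beta_{ij}$ is a combination of $\beta_{0i}$ and $\beta_{0j}$ with both coefficients nonzero. It follows that the $B_\e$ form a basis of $\tSym^2U^*$.

Let $A=\sum_iA_{0i}$. The form $q(A_*,A)$ is nondegenerate, so $A_*U$ and $AU$ are dual isotropic subspaces of $M_1$. Identify the first with $U$ by $A_*$, and the second with $U^*$ by the pairing. Then $M_1=U\oplus U^*\oplus E$, where $E$ is their orthogonal complement. This space has dimension $\nu$, and it is definite. That is clear if $\nu=1$. In the other case it holds because the positive and negative indices of $Q$ differ by $\nu$, and the orthogonal complement of $E$ in the fibre is hyperbolic.

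We have $A_*u=(u,0,0)$. The subspace $A_\e U$ is orthogonal to $AU$, so its $U$--component is zero. It is isotropic, so its $E$--component is zero. Hence $A_\e u=(0,B_\e u,0)$.

Write $A_ju=(P_ju,C_ju,\lambda_ju)$ with $\lambda_j:U\to E$. Since $A_j$ commutes with every $A_\e$, the argument for \eqref{E:rank} shows that $P_j$ is a scalar $p_j$. The form $C_j=q(A_j,A_*)$ is symmetric, and has rank one by (J4). The equation $q(A_j,A_j)=0$ reads
\[
 2p_jC_j(u,u')+\langle\lambda_ju,\lambda_ju'\rangle=0 .
\]
If $p_j=0$, then $\lambda_j=0$, so $A_j$ has rank two. This contradicts (J2). So $p_j\ne0$. Since $E$ is definite, $\lambda_ju=c_j(u)e_j$ for some nonzero $c_j\in U^*$ and $e_j\in E$, and $C_j$ is a multiple of $c_j^2$.

For $j\ne j'$ the form
\[
 q(A_j,A_{j'})=p_jC_{j'}+p_{j'}C_j+\langle e_j,e_{j'}\rangle\,c_j\otimes c_{j'}
\]
has rank two by (J4). So $c_j$ and $c_{j'}$ are independent. The form is also symmetric, so $\langle e_j,e_{j'}\rangle=0$. Thus the $e_j$ form an orthogonal basis of $E$. Over $\bC$ we may rescale $e_j$ and $c_j$ so that $\langle e_j,e_j\rangle=-1$. The monodromy logarithms then form a basis of the space of operators \eqref{E:model}, and the $A_\e$ span $\{N(0,B,0)\}$.
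\end{proof}

\subsection{Proof of Theorem \ref{T:num}}

In case (a), take the orbit of Section \ref{S:cone} with $a=h^{2,0}$ and $\nu=h^{1,1}-2h^{2,0}$. The assertion follows from Lemmas \ref{L:red}(a) and \ref{L:recog}.

For (b) and (c), let $(M;A_1,\dots,A_8)$ be the orbit with $a=3$ and $\nu=1$, with its generators renumbered. It has Hodge numbers $(3,7,3)$ and rank $13$. Put $k=1$ in case (b) and $k=2$ in case (c). Form the tensor product $M\otimes\mathsf S^k$, using a new variable with index $0$ for the second factor. Its Hodge numbers are $(3,10,10,3)$ or $(3,10,13,10,3)$. After a Tate twist and the addition of a constant polarized Hodge structure, it becomes a rational nilpotent orbit in nine variables with Hodge numbers $\bh$.

Suppose that an algebraic local variation $(V;N_0,\dots,N_8)$, of any weight and rank, has the same Jordan type. Then $N_0$ has $13$ blocks of size $k+1$, and its other blocks have size one. Put
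\[
 G=\tGr_k^{W(N_0)}\simeq\tim\,N_0^k,
\]
and let $T$ be the primitive part of $\tGr_0^{W(N_0)}$. By (H3), $G$ underlies a local variation of rank $13$ in eight variables. We claim that it has Jordan type $\mathcal J(3,1)$.

For a nilpotent operator $N$ on a space $Y$, write $[Y,N]$ for the $\fsl_2$--module with the same Jordan blocks. It is determined by the dimensions of the graded pieces of $W(N)$. Fix $I\subset\{1,\dots,8\}$. By (H1) and the primitive decomposition for $N_0$,
\[
 [V,N_0+N_I]\ \simeq\ \big([G,N_I]\otimes\mathsf S^k\big)\oplus[T,N_I].
\]
By hypothesis, the left side agrees with $[M,A_I]\otimes\mathsf S^k$ up to trivial summands. So each nontrivial irreducible module occurs in $[G,N_I]\otimes\mathsf S^k$ at most as often as in $[M,A_I]\otimes\mathsf S^k$.

Write $[M,A_I]=\alpha\,\mathsf S^2\oplus\beta\,\mathsf S^1\oplus\gamma\,\mathsf S^0$. Comparing highest weights shows that $[G,N_I]$ has the same form, with multiplicities $\alpha',\beta',\gamma'$ say. The multiplicities of $\mathsf S^{k+2}$, $\mathsf S^{k+1}$ and $\mathsf S^k$ give
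\[
 \alpha'\le\alpha,\qquad\beta'\le\beta,\qquad\alpha'+\gamma'\le\alpha+\gamma .
\]
On the other hand,
\[
 2\alpha'+2\beta'+(\alpha'+\gamma')=13=2\alpha+2\beta+(\alpha+\gamma).
\]
So all three inequalities are equalities, which proves the claim.

By Lemma \ref{L:recog}, $G$ does not occur at infinity. By Lemma \ref{L:red}(b), it does. This contradiction completes the proof. \qed

\section{Cones attached to number fields}\label{S:field}

\subsection{The modules}

Let $n$, $d$ and $a$ be as in Theorem \ref{T:field}. Choose a totally real field $K$ of degree $d$ whose only subfields are $\bQ$ and $K$; for instance, one whose Galois closure has group $S_d$. We will use the following property:
\begin{equation}\label{E:stab}
 \text{if $0\ne A\subsetneq K$ is a $\bQ$--subspace, $y\in K$ and $yA\subset A$, then $y\in\bQ$.}
\end{equation}
It holds because such $y$ form a proper subfield. In particular, a hyperplane $\fb\subset K$ satisfies $u\fb\ne u'\fb$ whenever $u$ and $u'$ are independent over $\bQ$. Therefore
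\begin{equation}\label{E:span}
 A\cdot\fb=K\qquad\text{whenever }\dim A\ge2 .
\end{equation}

Choose $c\in K$ that is positive under exactly $a$ of the real embeddings. The form
\[
 \langle u,v\rangle=\mathrm{Tr}_{K/\bQ}(cuv)
\]
has signature $(a,d-a)$. Let $U\subset K$ be a positive definite $\bQ$--subspace of dimension $a$, and let $\pi$ be the orthogonal projection onto $U$. Put
\[
 M_0=U,\qquad M_1=\dots=M_{n-1}=K,\qquad M_n=K/U^\perp,
\]
and pair $M_k$ with $M_{n-k}$ by $\langle\,,\rangle$. For $x\in K$, let $L_x:M_k\to M_{k+1}$ be multiplication by $x$. These operators commute and are self-adjoint. We identify $\fa=\{L_x\}$ with $K$.

The element $L_1$ is Lefschetz. Its primitive spaces are $U\subset M_0$ and $U^\perp\subset M_1$, so it is positive. Choose a basis $x_1,\dots,x_d$ of $K$ close to $1$, and put $N_i=L_{x_i}$. By Section \ref{S:mod}, these operators define a rational Hodge--Tate nilpotent orbit with Hodge numbers $(a,d,\dots,d,a)$.

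\subsection{Absence of walls}

\begin{lemma}\label{L:nowall}
The module $(M,\fa)$ has no walls.
\end{lemma}

\begin{proof}
Let $\fb\subset K$ be a $\bQ$--hyperplane. The space $\fz(\fb)$ is defined over $\bQ$. So it is enough to show that every rational $\Gamma\in\fz(\fb)$ is some $L_y$.

Suppose first that $n=2$, so that $a\ge3$. Write $\fb^\perp=\bQ\beta$. The commutation condition is that $\langle\Gamma u,xu'\rangle=\langle\Gamma u',xu\rangle$ for $x\in\fb$ and $u,u'\in U$. Equivalently,
\[
 u'\,\Gamma u-u\,\Gamma u'=\omega(u,u')\,\beta
\]
for an alternating $\bQ$--valued form $\omega$ on $U$. Multiply by $u''\in U$ and sum over cyclic permutations. The left sides cancel, and we get
\[
 \omega(u,u')\,u''+\omega(u',u'')\,u+\omega(u'',u)\,u'=0 .
\]
Any two independent vectors of $U$ belong to an independent triple, so $\omega=0$. Thus $\Gamma u/u$ is a constant $y\in K$, and $\Gamma=L_y$.

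Now suppose that $n\ge3$, so that $M_2=K$. Fix $0\ne u_0\in U$. After subtracting some $L_y$, we may assume that $\Gamma u_0=0$. Let $0\ne u\in U$. Since $d\ge3$, the hyperplanes $\fb u$ and $\fb u_0$ have nonzero intersection. So $xu=x'u_0$ for some nonzero $x,x'\in\fb$. Applying $\Gamma$ gives
\[
 x\,\Gamma u=x'\,\Gamma u_0=0
\]
in the field $M_2$. Hence $\Gamma$ vanishes on $M_0$, and therefore on the $\fb$--submodule generated by $M_0$.

If $a\ge2$, this submodule is all of $M$, by \eqref{E:span}. If $a=1$, it contains $M_k$ for all $k\ge2$, again by \eqref{E:span}. In that case $n\ge4$. The restriction of $\Gamma$ to $M_1$ is adjoint to its restriction to $M_{n-2}$, and so it vanishes too.
\end{proof}

\subsection{Proof of Theorem \ref{T:field}}

By Lemma \ref{L:red}, both parts of the theorem follow if $(M,\fa)$ does not occur at infinity. We apply Proposition \ref{P:crit} with $N_0=L_1$ and $\fs=\fa$. Hypothesis (ii) is Lemma \ref{L:nowall}.

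For (i), it is enough to consider a rational endomorphism $g$ of degree zero that commutes with $\fa$. We have $g(xu)=x\,g(u)$ in $M_1$, for all $x\in K$ and $u\in M_0$. So $g$ acts on $M_1$ and $M_0$ as multiplication by some $y\in K$, and $yU\subset U$. By \eqref{E:stab}, $y\in\bQ$. Since $M_0$ generates $M$, the endomorphism $g$ is scalar.

For (iii), formula \eqref{E:Lambda} shows that $\Lambda:M_k\to M_{k-1}$ is $k(n+1-k)$ on $U$ and $(k-1)(n-k)$ on $U^\perp$. That is,
\[
 \Lambda|_{M_k}=(k-1)(n-k)+n\pi\qquad(1\le k\le n).
\]
Put
\[
 R_x=[[\Lambda,L_x],L_x]=\Lambda L_x^2-2L_x\Lambda L_x+L_x^2\Lambda .
\]
We must find $x\in K\otimes\bC$ with $R_x\notin\fa_\bC$.

Suppose that $n\ge3$, and take $x\in K\setminus\bQ$. As a map from $M_1=K$ to $M_2=K$,
\[
 R_x=-2x^2+n\,(\tad\,x)^2\pi .
\]
If this is a multiplication operator, then $(\tad\,x)^3\pi=0$. Multiplication by $x$ is semisimple, so $[x,\pi]=0$. Then $xU\subset U$, which contradicts \eqref{E:stab}.

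Suppose that $n=2$. Let $\sigma_1,\dots,\sigma_d$ be the embeddings of $K$, and let $f_1,\dots,f_d$ be the corresponding idempotents of $K\otimes\bC$. For $u\in U_\bC=M_0\otimes\bC$ we have
\[
 R_{f_i}u=2\pi(f_iu)-4f_i\,\pi(f_iu)=2\sigma_i(u)\big(\pi(f_i)-2f_i\,\pi(f_i)\big).
\]
Assume that $R_{f_i}=L_y$ with $y\in K\otimes\bC$. The ratio of two independent elements of $U$ generates $K$. So for $j\ne i$, the forms $\sigma_i$ and $\sigma_j$ are independent on $U_\bC$. Choosing $u$ with $\sigma_i(u)=0\ne\sigma_j(u)$, we find that $\sigma_j(y)=0$. Thus $y\in\bC f_i$, and hence $\pi(f_i)\in\bC f_i$. If this held for every $i$, then $\pi$ would commute with $K$, which contradicts \eqref{E:stab}. So some $R_{f_i}$ is not in $\fa_\bC$. \qed

\begin{remark}\label{R:sharp}
A Hodge--Tate degeneration of weight two requires $h^{1,1}\ge h^{2,0}$ \cite{GGR}. Suppose that equality holds. A rational element of the open cone then identifies $M_0$, $M_1$ and $M_2$. The $N_i$ become commuting operators that are self-adjoint for a definite form, so they generate a product of totally real fields. The cone is therefore realized at a cusp of a product of Hilbert modular varieties. If $h^{2,0}=1$, the cone is realized on an orthogonal modular variety. So the inequalities $h^{1,1}>h^{2,0}\ge3$ in Theorem \ref{T:field} are sharp in weight two, except possibly for $h^{2,0}=2$.
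\end{remark}

\begin{thebibliography}{GGR}

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[BPR]{BPR} P.~Brosnan, G.~Pearlstein and C.~Robles, \emph{Nilpotent cones and their representation theory}, arXiv:1602.00249.

\bibitem[CF]{CF} E.~Cattani and J.~Fernandez, \emph{Asymptotic Hodge theory and quantum products}, arXiv:math/0011137.

\bibitem[CK1]{CK1} E.~Cattani and A.~Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. \textbf{67} (1982), 101--115.

\bibitem[CK2]{CK2} E.~Cattani and A.~Kaplan, \emph{Degenerating variations of Hodge structure}, Ast\'erisque \textbf{179--180} (1989), 67--96.

\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986), 457--535.

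\bibitem[Ce]{Ce} S.~Cecotti, \emph{Special geometry and the swampland}, arXiv:2004.06929.

\bibitem[De]{De} P.~Deligne, \emph{Local behavior of Hodge structures at infinity}, in Mirror symmetry II, Amer. Math. Soc., 1997, 683--699.

\bibitem[FL]{FL} R.~Friedman and R.~Laza, \emph{Semi-algebraic horizontal subvarieties of Calabi--Yau type}, Duke Math. J. \textbf{162} (2013), 2077--2148.

\bibitem[GGR]{GGR} M.~Green, P.~Griffiths and C.~Robles, \emph{Extremal degenerations of polarized Hodge structures}, arXiv:1403.0646.

\bibitem[Hi]{Hi} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[KPR]{KPR} M.~Kerr, G.~Pearlstein and C.~Robles, \emph{Polarized relations on horizontal $\mathrm{SL}(2)$'s}, Doc. Math. \textbf{24} (2019), 1295--1360.

\bibitem[Kh]{Kh} N.~Khelifa, \emph{Global variations of Hodge structures of maximal dimension}, arXiv:2412.07053.

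\bibitem[LL]{LL} E.~Looijenga and V.~Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. \textbf{129} (1997), 361--412.

\bibitem[Ma]{Ma} R.~Mayer, \emph{Coupled contact systems and rigidity of maximal dimensional variations of Hodge structure}, arXiv:alg-geom/9712001.

\bibitem[Ro]{Ro} C.~Robles, \emph{Degenerations of Hodge structure}, arXiv:1607.00933.

\bibitem[Sc]{Sc} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\end{thebibliography}
\end{document}
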